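# Subgame-Perfect Equilibria in Two-Player Stochastic Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every two-player stochastic game with finitely many states and actions admits a subgame-perfect $\varepsilon$-equilibrium, for every $\varepsilon>0$. The payoff is the expected lower limit of the average stage payoff. The players use ordinary behavior strategies, with no correlation device, public lottery, or communication.

## 1 Introduction

In a stochastic game (Shapley, 1953) the players' actions determine their current payoffs and the law of the next state. For the long-run average payoff, Mertens and Neyman (1981) showed that zero-sum games have a value, and Vieille (2000a, 2000b) showed that two-player nonzero-sum games have $\varepsilon$-equilibria. Vieille's equilibria rest on min-max threats, which the punishing player may prefer not to carry out. It has remained open whether credible threats suffice, that is, whether a *subgame-perfect* $\varepsilon$-equilibrium exists.

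Existence is known in zero-sum games (see Mashiah-Yaakovi, 2015) and in recursive games with perfect information and deterministic transitions (Kuipers, Flesch, Schoenmakers, and Vrieze, 2021). For quitting games, which have one nonterminal state, Solan and Vieille (2001) gave a sufficient condition. Ashkenazi-Golan, Krasikov, Rainer, and Solan (2020) described limits of such equilibria by absorption paths, which combine discrete stages with periods of slow quitting. Recently Otte (2026) and Moustakas (2026) proved that every quitting game has an $\varepsilon$-equilibrium, and Cardozo (2026b) extended this to absorbing games. Cardozo (2026a) showed that subgame perfection can be achieved in quitting games with at most four players, but not always with five. For general Borel payoffs it can fail with two players (Flesch et al., 2014).

In this paper we settle the two-player question for the lower long-run average payoff. As in an absorption path, play is assembled from one-shot equilibria and slow moves. The construction runs backwards from promised continuation payoffs, and it either produces an equilibrium or stalls at a payoff that we call a *trap*. The hard case is a trap at which each player wants to preempt the other. A public lottery would lead out of it. Without one, we follow connected components of the sets of attainable payoffs, and count the one-shot equilibria that return to a component.

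The idea of following components by a degree count is due to Otte (2026); see the account in Cardozo (2026a). The main new steps are an induction on sets of states that keeps all equilibria inside prescribed components (Proposition 7.2), and a planar argument showing that these components contain the equilibria in which a player refuses to leave a cycle (Lemma 7.5). We also use self-generation (Abreu, Pearce, and Stacchetti, 1990), strict inequalities in the style of Everett (1957), monitored exits (Solan, 1999; Vieille, 2000a; Cardozo, 2026b), and jointly controlled lotteries (Aumann and Maschler, 1995). Lemma 5.4 is a variant of an argument of Thuijsman and Vrieze (1991).

The model and the result appear in Section 2. Sections 3–5 treat promises, slow play, and traps. Sections 6 and 7 study two special classes of games, and Section 8 completes the proof. Section 9 contains concluding remarks.

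## 2 The Model

**Definition 2.1.** A *stochastic game* $\Gamma$ consists of a finite set $S$ of states, a finite and possibly empty set $T$ of terminal states, finite action sets $A^1(s),A^2(s)$, stage payoffs $r(s,a)\in\mathbb R^2$, transitions $q(\cdot\mid s,a)\in\Delta(S\cup T)$, and terminal payoffs $g:T\to\mathbb R^2$.

The players move simultaneously and observe past states and realized actions. Once $\tau\in T$ is reached, the stage payoff is $g(\tau)$ forever. Player $i$'s payoff is
$$\mathbf E\Big[\liminf_{N\to\infty}\frac1N\sum_{n=1}^N r^i_n\Big].$$
A profile of behavior strategies is a *subgame-perfect $\varepsilon$-equilibrium* if, after every finite history, no player can gain more than $\varepsilon$ by changing her strategy.

**Theorem 2.2.** *Every two-player stochastic game admits a subgame-perfect $\varepsilon$-equilibrium, for every $\varepsilon>0$.*

**Notation.** Vector inequalities hold in both coordinates, and a scalar added to a vector is added to both. Statements about Player 1 also hold with the roles exchanged. In the game $\Gamma[C,w]$, each state $s\in S\setminus C$ is made terminal with payoff $w(s)$.

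The one-shot game $G(s,w)$ pays $g(s')$ if the next state $s'$ is terminal, and $w(s')$ otherwise. A vector $y$ also stands for the constant function $w=y$, and $Q_y$ is the payoff function of $G(s,y)$.

A mixed action profile $x$ is *live* if it terminates with probability 0. A *$y$-pattern* is a live equilibrium of $G(s,y)$. It is also a $y'$-pattern for all $y'\ge y$. An *exit* of player $i$ at a live $x$ is an action that terminates with positive probability against $x^{-i}$. A *joint exit* is a non-live pair of actions, neither of which is an exit. The *payoff* of an exit or a joint exit is the expected terminal payoff given termination. A *cycle payoff* is a convex combination of the average stage payoffs in recurrent classes of live stationary profiles.

A game is *rectangular* if at each state each player has a nonempty set of *continue* actions, pairs of continue actions are live, and all other pairs terminate surely. In such a game, $\bar a^i$ is player $i$'s highest payoff at a pair in which she alone does not continue ($-\infty$ if there is none). She *can signal* if she has two continue actions at some state. A rectangular game is *turn-based* if live transitions are deterministic and at each state at most one player has several continue actions.

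**Zero-sum games.** By Mertens and Neyman (1981), the value of a zero-sum stochastic game is the limit of its discounted values. For each $\eta>0$, each player has a strategy that guarantees it up to $\eta$, both for the payoff above and in all sufficiently long finite games.

Let $v^i(s)$ be player $i$'s min-max value. Her *floor game* at $\lambda$ is the zero-sum game with her payoffs in which she may also end the game at any stage and receive $\lambda$. She is *held at $\lambda$* if its value is $\lambda$ at every state; she is then held at all higher levels. Let $D$ be the set where this value exceeds $\lambda$. Optimal strategies for small discount rates do not use the floor in $D$. Hence on $D$ the floor value equals her min-max value in $\Gamma[D,\lambda]$.

**Topology.** A clopen set of equilibria of a finite game has an integer *index* (Ritzberger, 1994). The index is additive, and is 1 for the set of all equilibria. If the payoffs depend continuously on a parameter in a continuum, all sections of a clopen subset of the equilibrium graph have the same index.

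We also use two facts on compact sets. A component is the intersection of its clopen neighborhoods. If a continuum $X$ is not contained in the interior of a closed set $R$, then every component of $X\cap R$ meets $\partial R$.

## 3 Supported Payoffs

A *family* $E$ assigns a bounded set $E(s)\subset\mathbb R^2$ to each state. A *block* is a strategy profile together with a rule that stops play at some nonterminal histories. At each of these it *promises* a point of $E(s)$, where $s$ is the current state. A stopped play pays its promise. Other plays pay their payoff in $\Gamma$, which we call *real*.

Fix $\varepsilon\ge0$. After a history $h$, let $U^i(h)$ be player $i$'s best-reply payoff when real payoffs are lowered by $\varepsilon$. Let $L^i(h)$ be her payoff under the block when real payoffs are raised by $\varepsilon$.

**Definition 3.1.** A vector $y$ is *$\varepsilon$-supported* by $E$ at $s$ if for every $\eta>0$ there is a block from $s$ with
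$$U(s)\le y+\eta,\qquad L(s)\ge y-\eta,\qquad U(h)\le L(h)+\eta\ \text{ for all }h.\tag{1}$$
The support

- has *slack* $d$ if the first inequality holds even with all promises raised by $d$;
- has *progress* $\pi$ if the block stops with probability at most $1-\pi+\eta$;
- is *strong* if (1) holds with real payoffs raised by only $\varepsilon/2$ in $L$.

An *$\varepsilon$-solution* is a vector that is $\varepsilon$-supported by the empty family. We omit $\varepsilon$ when it is 0. A compact family is *$\varepsilon$-closed* if it contains every point that it $\varepsilon$-supports.

An $\varepsilon$-solution yields a subgame-perfect $3\varepsilon$-equilibrium from $s$. Support is preserved under limits. It is also transitive, since a promise can be replaced by a block, and slacks add up when this is done. A point $y\ne t$ that is supported by the single promise $t$ has positive progress.

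**Lemma 3.2.**

(a) *If $y$ is strongly $\varepsilon$-supported with progress $\pi$, and $0\le d\le\varepsilon\pi/2$, then $y+d$ is $\varepsilon$-supported with slack $d$.*

(b) *If every point of a family $N$ is $\varepsilon$-supported by $N\cup E$ with slack $d>0$, then every point of $N$ is $\varepsilon$-supported by $E$.*

**Proof.** (a) Raising the promises by $d$ raises $U$ by at most $d$. The unused $\varepsilon/2$ raises $L$ by $\varepsilon\pi/2$.

(b) Replace the promises in $N$ by blocks, repeatedly, with summable errors. Under any strategy of player $i$, her promised payoff plus $d$ times the number of completed blocks is a supermartingale, up to these errors. Promises are bounded, so the number of blocks is almost surely finite. The inequalities (1) therefore pass to the concatenation. ∎

## 4 Slow Play

**Definition 4.1.** A vector $\ell$ is *passable* if the following hold.

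- (P1) Every state has an $\ell$-pattern. For every $\eta>0$, every state can be reached from every other through live $\eta$-equilibria of the games $G(s,\ell)$.
- (P2) Each player $i$ is held at $\ell^i$.
- (P3) Let $Y(s)$ be the set of mixed actions $\beta$ of Player 2 with $Q^1_\ell(a,\beta)\le\ell^1$ for all $a$. If for some $\delta>0$ Player 1 has a mixed action $\alpha$ with $Q^1_{\ell+\delta}(\alpha,b)\ge\ell^1+\delta$ for all $b$, then she has one that forms an $\ell$-pattern with every $\beta\in Y(s)$. The same holds with the roles exchanged.

A *good exit* is an exit whose payoff $z$ is obtained at a $z$-pattern.

**Remark 4.2.** Given (P1), condition (P3) holds if the game is rectangular, or if no good exit has payoff at least $\ell$. Indeed, the action $\alpha$ in (P3) is live against all of $Y(s)$. In a rectangular game $Y(s)$ then consists of mixtures of continue actions, and Player 1's part of any $\ell$-pattern will do. In general $\alpha$ itself will do, unless Player 2 has an exit against $\alpha$ that pays him more than $\ell^2$. In that case his best exit is good and pays at least $\ell$.

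An *outlet* consists of an $\ell$-pattern and either a joint exit, or an action outside the pattern's support of one player, its *owner*. An exit or joint exit *fires* when it is played and play terminates. Any other action fires when it is played, and is then followed by a promise. We may shift the payoff received on firing by a constant. Below, $z$ is the resulting expected payoff, and firing counts as a real outcome.

**Proposition 4.3.** *Let $\ell$ be passable and let $y\ge\ell$.*

(a) *For every $s^*$, the vector $y$ is supported at every state by the promise $y$ at $s^*$. Here (P2) is needed only in $\Gamma[S\setminus\{s^*\},\ell]$.*

(b) *Fix an outlet, with $z^i=y^i$ if it has an owner $i$. If $0<\pi<1$ and $y'=(1-\pi)y+\pi z\ge\ell$, then $y'$ is supported at every state by $y$, with progress $\pi$. If $z\ge\ell$, then $z$ is a solution.*

(c) *Every cycle payoff $z\ge\ell$ that is generated by $\ell$-patterns is a solution.*

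*In a rectangular game, (P2) can be dropped in (a) and (b) for a player who cannot signal, unless she is the owner in the last claim of (b).*

**Proof.** Fix $\delta>0$ and raise $y$ and $z$ by $\delta$. In (c) this means adding $\delta$ to the payoff of the plays on which the main block below never stops. All promises are then at least $\ell+\delta$. At the end we let $\delta\to0$.

**Step 1: Main blocks.** These blocks may stop with *provisional* promises, which Step 3 removes.

For (a), follow a stationary profile of live $\eta$-equilibria that reaches $s^*$ almost surely. Stop with the provisional promise $y$ if an action outside the prescribed support is played, or if a distant deadline is missed. A player can gain only through her first such action, and she gains at most $\eta$.

For (b), make $K$ attempts, traveling to the outlet as in (a) before each one. In an attempt, the pattern is perturbed by giving probability at most $\theta$ to the action or actions of the outlet. Choose the firing probabilities $\pi_k$ so that $\prod_k(1-\pi_k)=1-\pi$, and set
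$$y_K=y,\qquad y_{k-1}=(1-\pi_k)y_k+\pi_kz.$$
Let $\xi^i_k$ be player $i$'s expected value of attempt $k$ given her realized action, minus $y^i_{k-1}$. Stop with the promise $y$ after the last attempt. Stop with the current $y_k$ as a provisional promise after an action outside the prescribed support, after a missed deadline, or once $|\sum_k\xi^i_k|>\eta$ for some $i$.

The owner has $\xi^i_k=0$. In the other cases, under the prescribed play, $\xi^i_k$ has mean 0, is $O(\theta)$, and has absolute mean $O(\pi_k)$. The total variance is thus $O(\theta)$, and by Kolmogorov's inequality the test rarely fails. After any history, following the block yields the current value $y_k$, and deviating gains $O(\eta+\theta)$. For the last claim of (b), take $y=z$ and $\pi=3/4$, and regard the last promise as provisional too.

For (c), play phases $k=k_0,k_0+1,\dots$. In phase $k$, travel to each recurrent class in turn, with deadline $k$. Play its patterns for a time proportional to its weight, for $k^4$ stages in all. Stop with a provisional promise equal to the (raised) cycle payoff after an action outside the support, after a missed deadline, or if the phase's average differs from the cycle payoff by more than $1/k$. By Chebyshev's inequality this is unlikely when $k_0$ is large. On every play that never stops, the averages converge to the cycle payoff.

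Thus every provisional promise has main blocks that satisfy (1) with arbitrarily small error, and that end provisionally with probability at most $1/2$.

**Step 2: Punishment blocks.** Fix a promise $w\ge\ell+\delta$ and small numbers $\rho\ll\theta$. Call $s$ *deadly* if Player 2 has a mixed action $\tilde\beta$ with $Q^1_{\ell+\delta}(a,\tilde\beta)<\ell^1+\delta$ for all $a$. At any other state, by the minimax theorem and (P3), Player 1 has a mixed action that forms an $\ell$-pattern with all of $Y(s)$.

Player 1 plays these actions, and Player 2 follows an $\eta$-optimal strategy in her floor game at $\ell^1$. The block stops with the promise $w$ at the first of the following times:

1. $n$ stages have passed;
2. the sum of the termination probabilities, given Player 1's realized actions, exceeds $\theta$;
3. Player 2's prescribed action is at distance more than $\rho$ from $Y(s)$;
4. one stage has been played at a deadly state.

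At a deadly state the players use an $\ell$-pattern, with probability $\rho$ moved to $\tilde\beta$. In case (a), reaching $s^*$ ends the block and counts as termination.

Player 1 may take the floor at any time, so from the start she obtains at most $w^1+\eta$. Player 2 faces only parts of $\ell$-patterns, so he obtains at most $w^2$. At each stage Player 1's gain is $O(\rho)$, and is also bounded by a constant times the termination probability. Under the prescribed play that probability is $O(\rho)$. By rule 2, both $U$ and $L$ are therefore within $O(\theta)$ of $w$ after every history.

We claim that there is $c>0$, independent of small $\eta$ and large $n$, with the following property. Against every strategy of Player 1, with probability at least $c$, either play terminates, or the block lasts $n$ stages and her average payoff in it is at most $w^1+\theta$.

Suppose that termination has probability below $c$. Then rules 2 and 4 apply with probability $O(c/\theta)$ and $O(c/\rho)$. When rule 3 applies, she could gain a fixed amount $c_\rho>0$ and then take the floor, so it applies with probability $O((\eta+c)/c_\rho)$. For small $c$, the block therefore lasts $n$ stages with probability close to 1. Her expected $n$-stage average is at most $\ell^1+\eta$, and the claim follows from Markov's inequality.

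**Step 3: Concatenation.** After each provisional promise, play a punishment block against each player and then a main block. In round $k$ use errors $\eta2^{-k}$, and take $n$ larger than $k$ times the elapsed time.

Under the prescribed play, from any history, the expected number of further rounds is bounded. The loss in $L$ is thus $O(\theta+\eta)$.

Under any strategy of player $i$, her promises $w^i_k$ form a supermartingale up to summable errors, and so they converge. On the event that there are infinitely many rounds, Step 2 and the conditional Borel–Cantelli lemma give infinitely many punishment blocks with a low average. The lower limit of her averages is then at most $\lim_kw^i_k+\theta$. The increase in $U$ is thus also $O(\theta+\eta)$, and (1) follows.

Finally, consider a player who cannot signal in a rectangular game. Outside the excepted case, a main block ends provisionally with probability at most $1/2$ whatever she does. She need not be punished. ∎

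## 5 Traps

Let $\varepsilon>0$, let $F$ be $\varepsilon$-closed, and let $Z(s)$ be a component of $F(s)$ for each $s$. Consider the hypothesis:

(H) For every nonempty $C\subsetneq S$ and all $w(s)\in Z(s)$, $s\notin C$, each $Z(s)$ with $s\in C$ contains a solution of $\Gamma[C,w]$.

**Lemma 5.1.** *Assume (H), and fix $s_0$ and $y_0\in Z(s_0)$. Either $Z(s_0)$ contains an $\varepsilon$-solution, or there is a vector $t\in\bigcap_sZ(s)$, called a* trap*, with the following properties.*

- (T1) *No point of any $Z(s)$ is strongly $\varepsilon$-supported by $t$ with positive progress.*
- (T2) *Each player $i$ is held at $t^i$ in $\Gamma[C,t]$ for every $C\subsetneq S$. In $\Gamma$, either she is held at $t^i$, or $v^i$ is a constant larger than $t^i$ and she is held at $v^i$.*
- (T3) *$t^i\ge\min\{y_0^i,\ v^i(s_0)-\varepsilon\}$ for each $i$.*

**Proof.** For now, allow promises only at $s_0$. As long as possible, choose $y_{k+1}\in Z(s_0)$ that is $\varepsilon$-supported by $y_k$ with slack 1. If this goes on forever, each limit point of $(y_k)$ is so supported by another limit point. By Lemma 3.2(b) these points are $\varepsilon$-solutions.

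Otherwise, let $t\in Z(s_0)$ be $\varepsilon$-supported by the last $y_k$ with maximal slack. By Lemma 3.2(a), no point of $Z(s_0)$ is strongly $\varepsilon$-supported by $t$ with positive progress. Since $t$ is $\varepsilon$-supported by $y_0$, and player $i$ can use an almost optimal max-min strategy, (T3) holds.

Let $C\ni s_0$ be the set of states $s$ at which no point of $Z(s)$ is strongly $\varepsilon$-supported with positive progress by the promise $t$ at $s_0$. If $C\ne S$, choose such points $w(s)$ outside $C$. Then (H) yields such a point at $s_0$, a contradiction. So $C=S$. The solutions of $\Gamma[S\setminus\{s_0\},t]$ given by (H) therefore equal $t$. Hence $t\in Z(s)$ for all $s$, and (T1) holds with promises at all states.

If player $i$ is not held at $t^i$ in $\Gamma[C,t]$, let $D$ be the set where her floor value exceeds $t^i$. The solution of $\Gamma[D,t]$ given by (H) pays her more than $t^i$, contradicting (T1).

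Now let $f$ be her floor value in $\Gamma$ at a level $\lambda\ge t^i$. She is held at $t^i$ in $\Gamma[S\setminus\{s\},t]$, so $f\le f(s)$ everywhere. Thus $f$ is constant, and it equals $v^i$ if it exceeds $\lambda$. Taking $\lambda=t^i$ and then $\lambda=v^i$ gives (T2). ∎

In the second case of (T2) we call player $i$ *saturated* and set $\ell^i=v^i$. Otherwise we set $\ell^i=t^i$.

**Lemma 5.2.** *Suppose that $\ell$ is passable and $\ell\le t+\varepsilon$. Let $z$ be the payoff of a joint exit at an $\ell$-pattern, or of an exit of player $i$ at an $\ell$-pattern with $z^i=t^i$. Then $z^j<t^j$ for some saturated player $j$.*

**Proof.** Lower by $\varepsilon$ all real payoffs except the payoff on firing. Then $\ell-\varepsilon$ is passable. It is at most $t$, and strictly below $t$ in the unsaturated coordinates. If the claim fails, Proposition 4.3(b) applies to an initial part of the segment from $t$ to $z$. That part lies in $Z(s)$, contradicting (T1). ∎

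**Lemma 5.3.** *Suppose that both players are saturated and every state has a $t$-pattern. Then there is $z\ge\ell$ that is the payoff of a good exit, a cycle payoff generated by $\ell$-patterns, or a convex combination of payoffs of joint exits at $\ell$-patterns.*

**Proof.** Let $\alpha$ and $\beta$ be limits of optimal stationary strategies in the two players' discounted max-min problems. Then $Q^1_\ell(\alpha,b)\ge\ell^1$ for all $b$, and $Q^2_\ell(a,\beta)\ge\ell^2$ for all $a$.

If $x$ is a $t$-pattern, then $(\alpha,x^2)$ is live, because $t<\ell$. If some exit against $\alpha$ pays Player 2 at least $\ell^2$, his best exit is the required good exit. So assume that all of them pay him less than $\ell^2$, and symmetrically for Player 1. Then $(\alpha,\beta)$ is an $\ell$-pattern at every state.

Restrict Player 1 to mixtures of the actions $(1-\theta)\alpha+\theta a$, where $a$ is not an exit at $(\alpha,\beta)$, and restrict Player 2 similarly. For small $\theta$, each exit of Player 1 pays her less than $\ell^1$ in $G(s,\ell)$, by a fixed margin, against all restricted actions. Delete these exits from her discounted optimal strategy and renormalize. For small discount rates, the result is a restricted strategy that still satisfies her Shapley inequalities. Her discounted values tend to the constant $\ell^1$. Hence her value in the restricted game is $\ell^1$ when Player 2 may also end that game with payoff $\ell^1$. The same holds for Player 2.

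Let both players use $\eta$-optimal strategies of these games for $n$ stages, with $n$ large. Only joint exits can terminate. If termination has probability at least $\sqrt\eta$, its conditional payoff is at least $\ell-\sqrt\eta$. Otherwise the expected average payoff is at least $\ell-O(\sqrt\eta)$, and the state frequencies are almost invariant under $(\alpha,\beta)$. Let $\eta,\theta\to0$. ∎

The next lemma does not involve a trap.

**Lemma 5.4.** *Let $f$ be Player 1's floor value at $\lambda$, and suppose that $\mu:=\max f>\lambda$. There is a stationary $\alpha$ such that $Q^1_\mu(\alpha,b)\ge\mu$ for all $b$, at the states where $f=\mu$. Moreover, suppose that at these states, whenever $b$ is live against $\alpha$, every non-live pair $(a,b)$ has conditional terminal payoff less than $\mu$ for Player 1.*

*Then some nonempty $D\subset\{f=\mu\}$ is closed under $\alpha$ and the actions that are live against it, and every recurrent class so formed in $D$ gives Player 1 an average of at least $\mu$.*

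**Proof.** Let $f_\rho$ be the discounted values, $\mu_\rho=\max f_\rho$, and $h_\rho=(f_\rho-\mu_\rho)/\rho$. Along a subsequence, optimal strategies converge to some $\alpha$, and $h_\rho\to h\in[-\infty,0]^S$. The first claim is the limit of the Shapley inequality.

Put $D=\{h>-\infty\}$. For $s\in D$ and $b$ live against $\alpha$, termination contributes at most $\mu_\rho$ to that inequality. Subtracting $\mu_\rho$, dividing by $\rho$, and passing to the limit gives
$$\mu+h(s)\le r^1(s,\alpha,b)+\sum_{s'}q(s'\mid s,\alpha,b)\,h(s').$$
This implies both assertions about $D$. ∎

## 6 Rectangular Games

In this section $\Gamma$ is rectangular and *connected*: every state can be reached from every other by continue actions. By perturbing patterns, (P1) holds at $\ell$ as soon as every state has an $\ell$-pattern.

### 6.1 Options

A *class* of Player 1 is a pair $(D,\alpha)$, where $\alpha$ is a stationary strategy in continue actions, and $D$ is closed and strongly connected under $\alpha$ and Player 2's continue actions. Its *outcomes* are the payoffs of Player 2's exits against $\alpha$ in $D$, and the averages in the recurrent classes of his pure stationary continue strategies. Its *security* is Player 1's lowest payoff in an outcome.

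An *option* of Player 1 is an outcome $z$ of one of her classes that is best for Player 2, and its *level* is $z^1$. The option is *firm* if $z^1\ge\bar a^1$ and no class inside $D$ has security above $z^1$.

**Lemma 6.1.** *Let $\lambda\ge\bar a^1$. Player 1 is held at $\lambda$ if and only if none of her classes has security above $\lambda$. If she is not held, some class has maximal security. If every class with security above $\lambda$ contains $s^*$, she is held at $\lambda$ in $\Gamma[S\setminus\{s^*\},\lambda]$.*

**Proof.** In a class she guarantees its security. Conversely, suppose that she is not held, and apply Lemma 5.4. Since $\mu>\bar a^1$, the strategy $\alpha$ uses only continue actions, and the additional assumption of that lemma holds. A minimal closed subset of $D$ is a class with security at least $\mu$, which is the largest possible. If $s^*$ is terminal with payoff $\lambda$, the same argument yields a class that avoids $s^*$. ∎

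Consequently, if an option has level at least $\bar a^1$, there is a firm option inside its class with at least the same level.

Let $z$ be a firm option on $D$, and let $y^1\le z^1$. Restrict the game to $D$, and turn each continue action of Player 1 that may leave $D$ into an exit followed by the promise $y$. In this game $z$ is passable: Player 1 is held by Lemma 6.1, and Player 2 is held by $\alpha$. Proposition 4.3 gives:

(O) *A firm option $z$ of player $i$ is supported on its class, with progress 1, by any $y$ with $y^i\le z^i$.*

A player is *lazy* if she cannot signal and her only class, which is all of $S$, has security above $\bar a^i$. Her option is then passable in $\Gamma$, and is a solution.

### 6.2 Corners

Suppose that no player is lazy, and fix $\delta>0$. For each $i$ choose $z_i$ to be the payoff of her best exit or, if she can signal, possibly a firm option. Make the choice so that $m^i:=z_i^i$ is at least $\bar a^i$ and at least all her securities. If she can signal, require also that none of her options has level above $m^i+\delta$.

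Every $y\ge m$ is passable, and all continue profiles are $y$-patterns. We call $p=m+\delta$ a *corner*. If $z_1^2\ge m^2$, then $z_1$ is a solution by Proposition 4.3. The game is *preemptive* if
$$z_1^2<m^2\qquad\text{and}\qquad z_2^1<m^1.$$

Each $z_i$ defines an outlet of player $i$. This is clear for an exit. For an option $(D,\alpha)$, she has two continue actions at some state of $D$, for otherwise $D$ would be closed and she could not signal. Use an action in the support of $\alpha$ as the outlet, and another one in the pattern. Let $4\delta\le\varepsilon$. Raising the outlet's payoff by at most $2\delta$, we obtain from (O) and Proposition 4.3(b):

(M) *Let $y\ge m$ and $y^1\le m^1+2\delta$. Every point $y'\ge m$ of the segment from $y$ to $(y^1,z_1^2)$ is strongly $\varepsilon$-supported by $y$, with progress at least a constant times $\|y-y'\|$.*

For an $\varepsilon$-closed $F$, let $F^\kappa\subset F$ be the family of points that $F$ $\varepsilon$-supports with slack $\kappa$. It is $\varepsilon$-closed.

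**Lemma 6.2.** *Let $\Gamma$ be preemptive and $4\delta\le\varepsilon$. There is $\kappa\in(0,\delta/2]$, the same for all $\varepsilon$-closed families $F$ in a given bounded region, with the following property. Let $u\ge m+2\delta$ lie in a component of some $F(s)$ that is not contained in $\{y>m+2\delta\}$. Then $p\in F^\kappa(s')$ for all $s'$.*

*Moreover, let $F'$ be $\varepsilon$-closed with $F^\kappa\subset F'\subset F$, and let $K\ni p$ be clopen in $F'(s')$. The index of the equilibria of $G(s',p)$ with payoff in $K$ is the sum of two indices in $G(s',u)$: that of the live equilibria, and that of the non-live equilibria whose payoff plus $\kappa$ lies in $K$.*

**Proof.** The component of $u$ in $F(s)\cap\{y\ge m+2\delta\}$ contains a boundary point of this quadrant, say with $y^1=m^1+2\delta$. By (M), move down to the height $p^2-\kappa$, and then left to $p-\kappa$. The progress is at least a constant times $\delta$. For small $\kappa$, Lemma 3.2(a) gives $p\in F^\kappa$. By Proposition 4.3(a), we have also obtained a continuum $Y\subset\{y\ge m+\delta/2\}$ that contains $u$ and $p$ and lies in every $F(s')$.

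For $y\in Y$, every exit is strictly worse than continuing against every continue profile. The non-live equilibria of $G(s',y)$ therefore terminate with probability at least some $\pi_0>0$, uniformly in $y$. Take $\kappa\le\varepsilon\pi_0/2$. Their payoffs plus $\kappa$ then lie in $F^\kappa(s')$. So both the live equilibria, and the non-live ones whose payoff plus $\kappa$ lies in $K$, form clopen subsets of the equilibrium graph over $Y$. Their indices are constant.

At $y=p$, the live equilibria pay $p\in K$. The payoff of a non-live equilibrium is joined to its translate by $\kappa$ by a segment in $F'(s')$. Hence one lies in $K$ if and only if the other does. ∎

**Lemma 6.3.** *If $\Gamma$ is not turn-based and $F$ is closed, then $F(s)\cap\{y\ge m\}$ is convex.*

**Proof.** By Proposition 4.3(a) this set does not depend on $s$. Let $y,y'$ belong to it. If both players have two continue actions at one state, they mix uniformly between them, and the promise is $y$ or $y'$ according to whether the choices match. If some live pair has a random transition, they play it, and the promise is $y$ or $y'$ according to the next state. In both cases, any other continue action is followed by whichever of $y,y'$ is worse for the deviator. This supports a strict convex combination of $y$ and $y'$. A closed set with this property is convex. ∎

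## 7 Turn-Based Games

In this section $\Gamma$ is turn-based and connected. We view continue actions as *edges* of a graph on $S$. At a state with several edges, they are *owned* by the player who chooses among them. If $C$ is strongly connected and contains a cycle, then $\Gamma[C,w]$ is turn-based, and the edges that leave $C$ become exits of their owners.

**Definition 7.1.** Let $\Gamma$ be preemptive with corner $p=m+\delta$, and assume that no cycle payoff is at least $p$. Let $F$ be a closed family with $p\in F(s)$ for all $s$, and let $Z(s)$ be the component of $p$. The pair $(F,p)$ is an *anchor* if, for every $s$ and every sufficiently small clopen neighborhood $K$ of $Z(s)$, the equilibria of $G(s,p)$ with payoff in $K$ have nonzero index.

This index is the same for every continuation $w$ with $w(s')\in Z(s')$ for all $s'$. In particular, $G(s,w)$ has an equilibrium with payoff in $Z(s)$.

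**Proposition 7.2.** *Let $(F,p)$ be an anchor.*

(a) *Hypothesis (H) holds.*

(b) *If $F$ is $\varepsilon$-closed and $4\delta\le\varepsilon$, then every $Z(s)$ contains an $\varepsilon$-solution.*

### 7.1 Connecting solutions to the corner

Let $F$ be $\varepsilon$-closed, with $\varepsilon>0$, and let $D\subset S$. A point is *available* if it lies in $F(s)$ for all $s\in D$. It *travels* if membership in $F(s)$ for one $s\in D$ makes it available.

**Lemma 7.3.** *Let $I$ be a segment of the line $y^1=c$ whose points travel. Let Player 1 own the edges at $s\in D$. Suppose that each of her actions at $s$ either is an exit that pays her at most $c$, or can be followed by a promise in $F$ that does. Suppose also that she has a mixture $\alpha$ of edges inside $D$ against which no exit pays Player 2 more than the height of the lowest point of $I$.*

(a) *If $y\in I$ is available, and an edge outside the support of $\alpha$ has a promise $x$ in $F$ with $x^1=c$, then $[y,x]\cap I$ is available.*

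(b) *If two edges at $s$ stay in $D$, the available points of $I$ form an interval.*

**Proof.** (a) She plays that edge with a small probability $\theta$, followed by $x$, and otherwise plays $\alpha$, followed by $y$. She is indifferent. Player 2 gains $O(\theta)\le\varepsilon$ from an exit, which is a real outcome. So $(1-\theta)y+\theta x$ is available if it lies in $I$. Iterate, and let $\theta\to0$.

(b) If $\alpha$ is pure, use (a). Otherwise, attach two available points to different edges in its support. This gives an available point strictly between them. ∎

**Lemma 7.4.** *Let $R=\{y\ge(\lambda,\mu)\}$, where $\lambda\ge-\infty$. Let $V\subset R$ be compact, let $X$ be a continuum with $X\cap R\subset V$, and let $z\in V$ satisfy $z^2=\mu$. Suppose that $X$ meets the line $y^2=\mu$, and that $[z,x]\cap R\subset V$ for every point $x$ of $X$ on this line. Let $x_0\in X$ satisfy $x_0^2\ge\mu$.*

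*Then the component of $z$ in $V$ contains $x_0$ or meets the side $y^1=\lambda$. If $x_0\in R$ and the points of $V$ on that side lie in one component, then the component of $z$ contains $x_0$.*

**Proof.** Otherwise there is a clopen $A\subset V$ with $z\in A$ and $x_0\notin A$, such that $A$ either misses the side or, when $x_0\in R$, contains all points of $V$ on it. All points of $X\cap R$ on the line $y^2=\mu$ lie in $A$. If $A$ contains the side, let $X'=X\cap(V\setminus A)$. If $A$ misses the side, then $X$ has no point on the line with $y^1\le\lambda$, and we add $X\cap\{y^1\le\lambda,\ y^2\ge\mu\}$ to $X'$. In both cases $X'$ is clopen in $X$, contains $x_0$, and misses the line. This contradicts the connectedness of $X$. ∎

Now let $(F,p)$ be an anchor, and let $\Gamma'=\Gamma[C,w]$ be connected, with $C\subsetneq S$ and $w(s)\in Z(s)$ for $s\notin C$. Assume that $F$ is $\varepsilon$-closed in both $\Gamma$ and $\Gamma'$. Let $t$ be a trap of $\Gamma'$, with a $t$-pattern at every state. Write $\bar a'$ for the exit levels of $\Gamma'$.

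**Lemma 7.5.** *Let $z$ be one of the following in $\Gamma'$:*

(i) *a firm option of a player $i$, with $z^i\ge t^i\ge\bar a'^i$, whose class $D$ has the fewest states among her options of level at least $t^i$;*

(ii) *the option of a lazy player, with $D=C$;*

(iii) *a cycle payoff $z\ge p'$, with $D=C$, where $p'$ is a corner of $\Gamma'$ that lies in $Z(s)$ for all $s\in C$.*

*Then $z\in Z(s)$ for all $s\in D$.*

**Proof.** The point $z$ is available. For an edge $e$, let $X_e$ be the set $Z(\cdot)$ at its head. If $e$ leaves $D$, put $w_e=w(\cdot)$ when it leaves $C$, and $w_e=t$ otherwise. Then $X_e$ contains $p$ and $w_e$, and $w_e$ pays the owner of $e$ no more than $z$ does. The point $z$ is passable in the game on $D$ in which these edges are exits with payoffs $w_e$.

Call a player *free* if she owns edges of $\Gamma$ at some state of $D$. Since $D\ne S$, some edge leaves $D$, and its owner is free. The definition of an anchor gives two facts.

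- (D1) Exits of $\Gamma$ pay their owner $i$ less than $p^i$. Hence, if $z\ge p$, then $z=w_e$ for some edge $e$.
- (D2) If no edge of Player 2 leaves $D$, then Player 1's options inside $D$ have level at most $p^1$. Indeed, they are options of $\Gamma$, and in $\Gamma$ she can signal.

**Case 1: Only one player, say Player 2, is free.**

We first check that $z^2\le p^2$ unless $z=w_e$ for some $e$. For his exits in $\Gamma$ this is (D1). In the remaining cases of (i) and (ii), $z$ is an option of Player 2, so (D2) applies. In (iii) we have $z^1>\bar a'^1$, so $z$ is a limit of his options, obtained from fully mixed stationary strategies.

Let $\beta$ be his part of the $z$-patterns. Let $\lambda$ be Player 1's best exit payoff against $\beta$ in $D$, let $\mu=\min\{z^2,p^2\}$, and let $R=\{y\ge(\lambda,\mu)\}$. Follow the leaving edges by $w_e$ if $\mu=z^2$, and by $p$ otherwise. Player 2 is then held at $\mu$; in the second case this follows from (D2) and Lemma 6.1. Player 1 cannot signal, so she need not be held.

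Let $V$ be the set of available points of $R$, and let $e$ be an edge that leaves $D$, with $w_e=z$ if $z^2>p^2$. By Proposition 4.3, the points of $R$ travel and $X_e\cap R\subset V$. By the same proposition, all points of $V$ on the side $y^1=\lambda$ can be moved toward the payoff of one exit of Player 1, so they lie in one component. Lemma 7.3(a) provides the horizontal segments that Lemma 7.4 requires. Apply that lemma to $z$ with $x_0=p$ if $\mu=z^2$, and to $p$ with $x_0=z$ otherwise. It joins $z$ to $p$.

In the remaining cases both players are free.

**Case 2: $z\le p$.** Let $R=\{y\ge z\}$, and let $e$ leave $D$. By Proposition 4.3, the points of $R$ travel and $X_e\cap R$ is available. Since $w_e$ is not interior to $R$, the component of $p$ in $X_e\cap R$ contains a boundary point $y$, say with $y^1=z^1$.

If an edge $e'$ of Player 1 leaves $D$, then $X_{e'}$ meets the line $y^1=z^1$. By Lemma 7.3(a), both $y$ and $z$ can be moved toward such a point, and so they are joined. Otherwise Lemma 7.3(b) joins them.

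**Case 3: $z\ge p$.** Here $z=w_e$ for some $e$. Points of $R=\{y\ge p\}$ travel along a fixed path, with deviations to other edges followed by $p$. In the same way $X_e\cap R$ is available, by playing $e$ surely. The component of $z$ in $X_e\cap R$ contains a boundary point of $R$, and Lemma 7.3(a) joins this point to $p$.

**Case 4: $z^1>p^1$ and $z^2<p^2$,** up to exchanging the players.

Player 2 owns an edge $e$ such that $X_e$ meets the line $y^2=z^2$. This is clear if one of his edges leaves $D$. If none does, he can signal in $\Gamma'$, and by (D2) $z$ is not an option of Player 1. So $z^2\ge t^2$ or $z\ge p'$, and any of his edges will do.

We choose $\lambda\in[p^1,z^1]$ so that the points of $R=\{y\ge(\lambda,z^2)\}$ travel.

- (4a) Suppose that $z$ is not an option of Player 1, or that she cannot signal in $\Gamma'$. Then no exit of Player 2 against an edge inside $D$ pays him more than $z^2$. Put $\lambda=p^1$. Points travel along a fixed path. Deviations of Player 1 are followed by $p$, and those of Player 2 by $z$ or by the vectors $w_{e'}$.
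- (4b) Otherwise we are in (i). Put $\lambda=\max\{p^1,t^1\}$. If $z^2\ge t^2$, then $R\subset\{y\ge t\}$. All points of the latter set travel throughout $C$, by (T2) and Proposition 4.3(a).
- (4c) If instead $z^2<t^2$, every class of Player 1 inside $D$ with security above $t^1$ covers $D$, by minimality. By Lemma 6.1 and Proposition 4.3(a), all points $y\ge(t^1,z^2)$ travel in $D$.

On $R$ we have $y^1\ge p^1$, so by (D1) no exit tempts Player 1 at the tail of $e$. Player 2 can therefore play $e$ surely, or mix it in any proportion with an edge followed by $z$. So Lemma 7.4 applies with $X=X_e$ and $x_0=p$. It joins $z$ to an available point $y\in R$ with $y^1=\lambda$.

It remains to join $y$ to whichever of $p$ and $t$ lies on the line $y^1=\lambda$. In (4a), use Lemma 7.3(a) with the promise $p$. In (4b), use Lemma 7.3(b) on $C$. In (4c), Player 1 has two edges into $C$ at some state of $D$, because she can signal and $C$ is connected. Both $p$ and $t$ lie above the height $z^2$ and are available on $C$, so one of the two parts of Lemma 7.3 applies. ∎

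### 7.2 Proof of Proposition 7.2

We prove by induction on $n$, for all games and anchors, that (b) holds when $|S|=n$, and that the conclusion of (H) holds when $|C|=n$.

**Step 1: Reductions.** In (a), treat the strongly connected components of $C$ in reverse topological order. A single state without a loop is handled by the remark after Definition 7.1. So we may assume that $\Gamma'=\Gamma[C,w]$ is connected.

For $\varepsilon>0$, let $F_\varepsilon$ consist of the points that satisfy (1) with promises in $F$ when the adjustments by $\varepsilon$ are applied to the promises as well. This family is $\varepsilon$-closed in both $\Gamma$ and $\Gamma'$, since each play is adjusted only once. As $\varepsilon\to0$, it decreases to $F$, and the components of $p$ decrease to $Z(s)$. Hence $(F_\varepsilon,p)$ is an anchor for small $\varepsilon$, and it suffices to find $\varepsilon$-solutions of $\Gamma'$ in its components. We rename $F_\varepsilon$ as $F$. In (b), put $C=S$ and $\Gamma'=\Gamma$.

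In both cases (H) holds in $\Gamma'$ by the induction hypothesis. Fix $s_0\in C$, and suppose that $Z(s_0)$ contains no $\varepsilon$-solution of $\Gamma'$. Let $t$ be the trap obtained from $y_0=p$. Each $G(s,t)$ has an equilibrium with payoff in $Z(s)$, and by (T1) it is live. So $t$-patterns exist, and $\ell$ is passable.

**Step 2: Options lie below the trap.** In (a), a player $i$ with $t^i\ge\bar a'^i$ has no option of level at least $t^i$. This follows from Lemma 7.5(i), (O), and (T1).

In (b), if $z_i$ is an option, then $t^i>p^i$. To see this, take $i=1$. The point $(p^1,z_1^2)$ is strongly $\varepsilon$-supported by $p$ on the class of $z_1$, and Lemma 7.3 joins it to $p$. If $t^1\le p^1$, it is also so supported by $t$, with progress 1, contradicting (T1).

In both cases, Lemma 6.1 shows that a saturated player has $t^i<\bar a'^i$. Since $t$-patterns exist, the exit that attains $\bar a'^i$ is then an exit of $\Gamma$, and her opponent can signal in $\Gamma'$. Thus $t^i<p^i$, and (T3) gives $\ell\le t+\varepsilon$.

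**Step 3: $t>\bar a'$.** Suppose that $t^1\le\bar a'^1$. Varying Player 2's action, we find a $t$-pattern at which an exit pays Player 1 exactly $t^1$. By Lemma 5.2, Player 2 is saturated. Then $t^2<\bar a'^2$, so by symmetry Player 1 is saturated too. Hence both players can signal, and $t<p$. There are no joint exits, so Lemma 5.3 and Proposition 4.3 give a solution $z\ge t$ that is an exit payoff or a cycle payoff.

If $z\ge p$, we are in (a), and Case 3 of Lemma 7.5 shows that $z\in Z(s)$. Otherwise $z^i<p^i$ for some $i$. By Lemma 7.3(b), the available points of $\{y\ge t\}$ meet each horizontal or vertical line in an interval. The component of $p$ in this set reaches the boundary of the quadrant, and so contains $t$. It therefore meets the line $y^i=z^i$, and so contains $z$. Both cases contradict (T1).

**Step 4: A new anchor.** In (a), no player is lazy in $\Gamma'$, by Lemma 7.5(ii) and (T1). Choose a corner $p'=m'+\delta'$ of $\Gamma'$ with $4\delta'\le\varepsilon$. In (b), keep $p'=p$. Steps 2 and 3 give $t>m'$. Then (M) and (T1) give $t>m'+2\delta'$.

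The set $Z(s)$ is not contained in $\{y>m'+2\delta'\}$. This is clear if $p$ lies outside this quadrant, as it does in (b). Otherwise take an edge $e$ that leaves $C$. By Proposition 4.3(b), $X_e\cap\{y\ge m'\}$ is available. The component of $p$ in this set reaches its boundary, because $w_e$ is not interior to it.

Hence $Z(s)$ contains a boundary point of $\{y\ge m'+2\delta'\}$. Move from it by (M), as in Lemma 6.2. If $\Gamma'$ were not preemptive, these moves would reach a solution $z_i$ of $\Gamma'$, raised by at most $2\delta'$ in coordinate $i$. This contradicts (T1). So $\Gamma'$ is preemptive and $p'\in Z(s)$. In (a), Lemma 7.5(iii) and (T1) show that no cycle payoff of $\Gamma'$ is at least $p'$.

By (T1), the non-live equilibria of $G(s,t)$ have payoffs outside $Z(s)$. These payoffs form a compact set. Choose a small clopen neighborhood $K_0$ of $Z(s)$ in $F(s)$ that misses it. The live equilibria then have nonzero index, by Definition 7.1. By Lemma 3.2(a), the non-live payoffs plus $\kappa$ also lie outside $K_0$. Lemma 6.2 with $u=t$ now shows that $(F^\kappa,p')$ is an anchor of $\Gamma'$. Its components are contained in the sets $Z(s)$.

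**Step 5: Conclusion.** In (b), repeat Steps 1–4 with $F_0=F$ and $F_{k+1}=F_k^\kappa$. Either we find an $\varepsilon$-solution in $Z(s_0)$, or $p\in F_\infty:=\bigcap_kF_k$. By compactness, $F_\infty$ $\varepsilon$-supports each of its points with slack $\kappa$. So in the second case $p$ is an $\varepsilon$-solution, by Lemma 3.2(b). This proves (b) for $|S|=n$. In (a), apply (b) to the anchor $(F^\kappa,p')$ of $\Gamma'$. ∎

## 8 Proof of Theorem 2.2

We show by induction on $|S|$ that every state has an $\varepsilon$-solution, for every $\varepsilon\in(0,1]$. Let $M$ bound all payoffs, and let $F(s)=Z(s)=[-M-1,M+1]^2$. This family is $\varepsilon$-closed, and (H) holds by the induction hypothesis and compactness.

Suppose that some state has no $\varepsilon$-solution. Let $t$ be the trap obtained from $y_0=(M,M)$. Then $\ell\le t+\varepsilon$, and all equilibria of the games $G(s,t)$ are live. We derive a contradiction.

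**Step 1: (P1) holds at $t$.** Otherwise, for small $\eta$, some nonempty $D\subsetneq S$ is closed under all live $\eta$-equilibria. Take increasingly accurate subgame-perfect equilibria of $\Gamma[D,t]$. By (T1), the probability of terminating in $T$ or staying in $D$ forever tends to 0, uniformly over histories. So all continuation payoffs tend to $t$, and all prescribed action profiles approach the set of $t$-patterns.

Let $x$ be a $t$-pattern. A live pair that can leave $D$ must include an exit at $x$, since otherwise it would be used by a live $\eta$-equilibrium near $x$. Near the $t$-patterns, the probability of moving to $S\setminus D$ is therefore at most a constant times the probability of terminating. This contradicts the previous paragraph.

**Step 2: $\ell$ is passable.** Suppose that some good exit has payoff at least $\ell$. Choose one whose payoff $z$ maximizes $z^1+z^2$ up to $\delta\le\varepsilon/2$. No good exit has payoff at least $z+\delta$, so $z+\delta$ is passable by Remark 4.2. Raising the payoff of this exit by $\delta$, Proposition 4.3(b) contradicts (T1). So there is no such exit, and $\ell$ is passable.

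**Step 3: The players are not both saturated.** Otherwise apply Lemma 5.3. A good exit is excluded by Step 2, and a cycle payoff by Proposition 4.3(c). Let $z\ge\ell$ be a convex combination of payoffs of joint exits. Lower the other real payoffs by $\varepsilon$, as in Lemma 5.2. Raise $t$ and the payoffs of these joint exits by $\delta$, and alternate short moves toward them in the proportions given by $z$. These moves stay above $t$. Letting their length and then $\delta$ tend to 0, we find that $(t+z)/2$ violates (T1).

**Step 4: No player is saturated.** Suppose that only Player 1 is. Take $\alpha$ from Lemma 5.4, with $\mu=\ell^1$. If $x$ is a $t$-pattern, then $(\alpha,x^2)$ is live, and by Step 2 it is a $t$-pattern.

We claim that if $b$ is live against $\alpha$, then every non-live pair $(a,b)$ has conditional payoff less than $t^1$ for Player 1. If not, let $\beta$ be the last point of the segment from $x^2$ to $b$ at which $(\alpha,\beta)$ is a $t$-pattern. There is then an action $a'$ with $Q^1_t(a',\beta)=t^1$ such that $(a',b)$ is non-live and pays her at least $t^1$. At $(\alpha,\beta)$, either $a'$ is an exit that pays her $t^1$, or $(a',b)$ is a joint exit. Both contradict Lemma 5.2.

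So Lemma 5.4 provides a set $D$, which we may take to be strongly connected. Define a rectangular game on $D$. Its continue actions are the support of $\alpha$ and the actions that are live against $\alpha$. Every other pair terminates with payoff $Q_t$; in $\Gamma$ this means stopping with the promise $t$ unless play has terminated. In this game $\bar a^1\le t^1$, and $(D,\alpha)$ has security above $t^1$. A firm option of level above $t^1$ now contradicts (T1), by (O).

**Step 5: A rectangular game.** By Lemma 5.2, at a $t$-pattern there is no joint exit, and no exit pays its owner $i$ exactly $t^i$. Let $x$ be a $t$-pattern, and let $B^i$ be the set of actions of player $i$ that are not exits at $x$. All pairs in $B^1\times B^2$ are live.

We have $Q^1_t(a,b)<t^1$ for all $a\notin B^1$ and $b\in B^2$. Otherwise, move $x^2$ toward $b$ until some $a'\notin B^1$ first pays $t^1$. At that $t$-pattern, $a'$ is either an exit that pays $t^1$ or part of a joint exit. The symmetric statement holds for Player 2.

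The equilibria of $G(s,t)$ therefore form finitely many disjoint sets $\Delta(B^1)\times\Delta(B^2)$, on each of which all other actions are strictly worse. At each state, choose one with nonzero index. Let $\Gamma^*$ be the rectangular game with these continue actions, on a closed and strongly connected set of states. Every other pair terminates with payoff $Q_t$. Then $\bar a<t$, and each exit of $\Gamma^*$ terminates in $\Gamma$ with probability bounded away from 0.

A solution of $\Gamma^*$ that is based on an exit or a cycle would thus contradict (T1). So no player is lazy and, for every choice of corner $p$, the game is preemptive and no cycle payoff is at least $p$. Likewise, by (O) and a passage to the limit, the levels of player $i$'s options are bounded away from $t^i$ from below.

We can therefore fix a small closed square $J$ centered at $t$ that lies in $\{y>m+2\delta\}$ for all small $\delta$. We take $J$ so small that, for $u\in J$, the one-shot games of $\Gamma^*$ with continuation $u$ have the same equilibria as with continuation $t$. The non-live ones pay $t$.

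**Step 6: Leaving the trap.** Work in $\Gamma^*$, with $\varepsilon'=4\delta$. Let $F_0$ be a large square, and let $F_{k+1}$ consist of the points that are $\varepsilon'$-supported by $F_k^\kappa\cup\{t\}$. Call $k$ *open* if, at some state, $p$ lies in a component of $F_k$ that meets $J$. The level 0 is open. If $k$ is open, then $p\in F_k^\kappa$ by Lemma 6.2.

If all levels are open, then $p\in N:=\bigcap_kF_k^\kappa$. Each point of $N$ is $\varepsilon'$-supported by $N\cup\{t\}$ with slack $\kappa$. By Lemma 3.2(b), $p$ is $\varepsilon'$-supported by $t$.

Otherwise, let $k+1$ be the first level that is not open. By Lemma 6.3, $\Gamma^*$ is turn-based. At every state, small clopen neighborhoods of the component of $p$ in $F_{k+1}$ miss $J$, and so they miss $t+\kappa$. By Lemma 6.2 and the choice of the continue actions, $(F_{k+1},p)$ is an anchor. Proposition 7.2(b) gives an $\varepsilon'$-solution of $\Gamma^*$ outside $J$.

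In both cases, a point outside $J$ is $\varepsilon'$-supported by $t$ in $\Gamma^*$. Let $\delta\to0$. A limit point differs from $t$ and is supported by $t$ in $\Gamma^*$, and hence in $\Gamma$. It has positive progress, which contradicts (T1). ∎

## 9 Discussion

The lower limit in the definition of the payoff is essential to Step 3 of Proposition 4.3, where a player who deviates forever receives infinitely many long blocks with a low average. We do not claim the theorem for the upper limit of the averages, or uniformly over long finite horizons. In recursive games, where nonterminal stage payoffs are 0, the averages converge along every play, and the upper and lower limits agree.

The restriction to two players is used in several places. It gives the minimax arguments of Sections 4–6, and it makes the payoff space a plane, on which Lemma 7.5 depends. By the example of Cardozo (2026a), the theorem fails with five players. We do not know whether it holds with three or four.

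## References

Abreu, D., Pearce, D., and Stacchetti, E. (1990). Toward a theory of discounted repeated games with imperfect monitoring. *Econometrica* 58.

Ashkenazi-Golan, G., Krasikov, I., Rainer, C., and Solan, E. (2020). Absorption paths and equilibria in quitting games. arXiv:2012.04369.

Aumann, R. J., and Maschler, M. (1995). *Repeated Games with Incomplete Information*. MIT Press.

Cardozo, M. (2026a). Subgame perfect equilibria in finite quitting games. arXiv:2612.27767.

Cardozo, M. (2026b). Uniform equilibrium in absorbing games with finitely many players. arXiv:2612.27766.

Everett, H. (1957). Recursive games. In *Contributions to the Theory of Games* III.

Flesch, J., Kuipers, J., Mashiah-Yaakovi, A., Schoenmakers, G., Shmaya, E., Solan, E., and Vrieze, K. (2014). Non-existence of subgame-perfect ε-equilibrium in perfect information games with infinite horizon. *International Journal of Game Theory* 43.

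Kuipers, J., Flesch, J., Schoenmakers, G., and Vrieze, K. (2021). Subgame perfection in recursive perfect information games. *Economic Theory* 71.

Mashiah-Yaakovi, A. (2015). Correlated equilibria in stochastic games with Borel measurable payoffs. *Dynamic Games and Applications* 5.

Mertens, J.-F., and Neyman, A. (1981). Stochastic games. *International Journal of Game Theory* 10.

Moustakas (2026). Approximate Nash equilibria in quitting games. Preprint, as cited in Cardozo (2026a, 2026b).

Otte (2026). Periodic approximate equilibria in n-player quitting games. Preprint, as cited in Cardozo (2026a, 2026b).

Ritzberger, K. (1994). The theory of normal form games from the differentiable viewpoint. *International Journal of Game Theory* 23.

Shapley, L. S. (1953). Stochastic games. *Proceedings of the National Academy of Sciences* 39.

Solan, E. (1999). Three-player absorbing games. *Mathematics of Operations Research* 24.

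Solan, E., and Vieille, N. (2001). Quitting games. *Mathematics of Operations Research* 26.

Thuijsman, F., and Vrieze, O. J. (1991). Easy initial states in stochastic games. In *Stochastic Games and Related Topics*. Kluwer.

Vieille, N. (2000a). Two-player stochastic games I: A reduction. *Israel Journal of Mathematics* 119.

Vieille, N. (2000b). Two-player stochastic games II: The case of recursive games. *Israel Journal of Mathematics* 119.
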